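\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{Loss of uniqueness from smooth data for the supercritical dissipative quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the forced quasi-geostrophic equation
\[
\partial_t\theta+u\cdot\nabla\theta+\nu|D|^\alpha\theta=f,\qquad u=\nabla^\bot|D|^{-1}\theta,\qquad x\in\T^2,
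\]
in the whole supercritical range $\alpha\in]0,1[$. For every $k$ we construct a force, bounded in time with values in $C^k$, for which the zero datum has two different solutions. Both are continuous and obey the energy equality. They are smooth in space except at one instant, at which they separate. The proof builds a cascade of waves that can be followed through its singularity, and then a nonzero solution of the linearized equation that emerges from the singular time.
\end{abstract}

\section{Introduction}

This paper is concerned with the 2D dissipative quasi-geostrophic equation
\begin{equation}\label{QG}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+\nu|D|^\alpha\theta=f,\\
u=\nabla^\bot|D|^{-1}\theta
\end{cases}
\end{equation}
on $\T^2=(\mathbb R/2\pi\mathbb Z)^2$. Here $\nu>0$, $\nabla^\bot=(-\partial_{x_2},\partial_{x_1})$, and $|D|^s$ multiplies the Fourier mode $n\neq0$ by $|n|^s$ and annihilates constants.

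The maximum principle makes $\alpha=1$ the critical exponent. Global regularity in that case is due to Kiselev, Nazarov and Volberg \cite{KNV} and to Caffarelli and Vasseur \cite{CV}; see \cite{CTV} for the forced equation. Constantin, Iyer and Wu \cite{CIW} and Miao and Xue \cite{MX} obtained global regularity for other values of $\alpha$ after replacing $u$ by $|D|^{\alpha-1}u$, which restores the critical balance. The balance may also be violated by a logarithm \cite{DKSV}. For \eqref{QG} itself with $\alpha\in]0,1[$, one has smooth solutions for a short time and Resnick's global weak solutions in $L^\infty_tL^2\cap L^2_tH^{\alpha/2}$ \cite{Res}. The question behind these works is whether the supercritical problem is globally well posed in some sense. In its weakest form, it asks whether smooth data and a regular force determine the solution.

The known non-uniqueness results for \eqref{QG} do not answer this. The solutions of Buckmaster, Shkoller and Vicol \cite{BSV} lie far below the energy class. Mengual and Solera \cite{MS}, building on \cite{CFMS}, found two Resnick solutions with zero datum and $f\in L^1_tH^s$ for $s<2-\alpha$. Their force lies below the threshold of local well-posedness, and it creates the singularity from which the solutions branch. With a regular force the singularity must be produced by the equation. Singularities with regular forces were obtained from cascades of layers by C\'ordoba and Mart\'inez-Zoroa \cite{CM} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} for the porous media equation, and in \cite{CDLM} for generalized quasi-geostrophic equations in Sobolev classes. Those results concern the solution up to the singular time.

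We show that the answer is negative for every supercritical exponent, however many spatial derivatives of the force are assumed bounded.

\begin{theorem}\label{main}
Let $\nu>0$, $\alpha\in]0,1[$ and $k\in\mathbb N$. There exist $T_*>0$, a force $f\in L^\infty([0,\infty[;C^k(\T^2))$, and two weak solutions
\[
\theta^\pm\in\mathcal C([0,\infty[\times\T^2)\cap L^2_{\rm loc}([0,\infty[;H^{\alpha/2})
\]
of \eqref{QG} with $\theta^\pm(0)=0$, which have the following properties.
\begin{enumerate}
\item[(i)] They are smooth in $x$, locally uniformly for $t\neq T_*$, and for all $t\ge0$
\[
\norm{\theta^\pm(t)}_{L^2}^2+2\nu\int_0^t\norm{|D|^{\alpha/2}\theta^\pm}_{L^2}^2\,\mathrm dt'=2\int_0^t\!\int f\theta^\pm\,\mathrm dx\,\mathrm dt'.
\]
\item[(ii)] They coincide on $[0,T_*]$, and $\theta^+(t)\neq\theta^-(t)$ for all $t>T_*$ close to $T_*$.
\end{enumerate}
\end{theorem}

The proof has two parts. We first construct a solution which is singular at $T_*$, smooth again afterwards, and very unstable just after $T_*$ (Proposition \ref{back}). It is a sum of nearly parallel waves. Each wave amplifies a minute transversal perturbation, which is then absorbed in the critical layers of that wave and sheared into the next one. Next we modify this solution slightly, so that its instabilities are linked into one solution $w$ of the linearized equation that vanishes to infinite order at $T_*$. Adding and subtracting $w$ gives $\theta^\pm$.

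\begin{remark}
For $k\geq4$, the $H^3$ norm of $\theta^\pm$ is unbounded as $t\uparrow T_*$. Otherwise there would be a strong continuation past $T_*$, and the $L^2$ estimate for differences would identify it with both solutions.
\end{remark}

\begin{remark}
The main difficulty is to pass beyond $T_*$. Before $T_*$ the old waves have no time to react to the young ones. After $T_*$ they do, and they are exponentially unstable. We therefore make each wave a periodic function of the phases of all earlier waves. Its feedback is then a sum of harmonics of those waves, and never reaches their unstable modes. All $\alpha<1$ are reached because the waves are stretched in pairs, so that the amplitude lost at a birth is small compared with the frequency gained.

Several ideas are borrowed. The use of nested layers with high order corrections comes from \cite{CM}, and Fourier truncation of earlier layers is used in \cite{ABC}. The instability is that of the sinusoidal shear flow \cite{MeS,FS}. The Gaussian pulse is a quasimode in the manner of H\"ormander, and the use of fast oscillations to couple modes is in the spirit of \cite{AS}. The passage from $w$ to $\theta^\pm$ is Golovkin's trick \cite{Gol,DM}, which is also used in \cite{MS}.
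\end{remark}

\begin{remark}
The theorem does not settle the unforced problem. The force depends on $k$, and no smoothness of $f$ in time is asserted.
\end{remark}

Section 2 fixes the parameters and the calculus of phases. Section 3 describes the evolution of the waves between births. Section 4 constructs the births and the singular solution. Theorem \ref{main} is proved in Section 5, with one lemma deferred to the appendix.

\section{Preliminaries}

Rescaling time and amplitude, we take $\nu=1$. We use the following notation.

\noindent$\diamond$ $\{F,G\}=\nabla^\bot F\cdot\nabla G$, $V^\bot=(-V_2,V_1)$ and $\langle s\rangle=(1+s^2)^{1/2}$. Also $\theta_{<j}=\sum_{i<j}\theta_i$, and similarly for other sequences.

\noindent$\diamond$ Each level $j$ has a large parameter $N_j$. In an estimate at that level, $X\lesssim Y$ means $X\le C_cN_j^{c}Y$ for every $c>0$, with $C_c$ independent of $j$ and $N_0$. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. The $N_j$ grow doubly exponentially, so $(C\log N_j)^j\lesssim1$, and a product of one factor $\lesssim1$ from each level $i\le j$ is $\lesssim1$.

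\noindent$\diamond$ A function is \emph{negligible} at level $j$ if it and each of its derivatives are $O(N_j^{-M})$ for every $M$. Implicit constants may depend on the number of derivatives.

\subsection{Parameters}

Fix $\delta>0$, small in terms of $\alpha$, and put $c_0=\alpha\delta^3/100$ and $\varepsilon=\delta c_0/10^4$. Then choose $\varepsilon'\ll\varepsilon$, then a large even integer $P$, and finally a large $N_0$. Set
\[
N_j=N_0^{(1+\delta)^j},\qquad B_j=N_j^{\varepsilon'},\qquad \ell_j=N_j^{100\varepsilon/(\delta P)},\qquad\gamma_j=(\ell_{j-1}/\ell_j)^{1/4}.
\]
In $N_j^C$ the constant depends only on $\alpha$. In $B_j^C$ it is absolute, and $\varepsilon'$ is so small that $B_j^C\le N_j^{\varepsilon/100}$. We have
\begin{equation}\label{ell}
\ell_j\le B_j,\qquad \ell_j^P=N_j^{c_0/100},\qquad(\ell_{j-1}/\ell_j)^{P/2}=N_{j-1}^{-50\varepsilon}.
\end{equation}
For $j\geq1$ define
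\[
\eta_j=N_j^{-\delta^3},\quad\lambda_j=N_{j+1}^{2\varepsilon}/\eta_j\quad(j\text{ odd});\qquad
\eta_j=\eta_{j-1}N_{j+1}^{2\varepsilon}N_j^{-4\varepsilon},\quad\lambda_j=N_j^\delta\quad(j\text{ even}).
\]
Starting from $a_0=1$ and $\kappa_1=\lceil N_1^{1/2}\rceil$, put
\[
a_j=\eta_ja_{j-1},\quad\kappa_{j+1}=\lambda_j\kappa_j,\quad\Omega_j=a_{j-1}\kappa_j,\quad d_j=\frac{\lambda_j}{\Omega_j},\quad T_j=(\kappa_j\Omega_j)^{-\frac\alpha{1+\alpha}}\log^2N_j .
\]
Wave $j$ will have amplitude $a_j$. It is born with frequency $\kappa_j$ in a shear of strength $\Omega_j$, gives birth at age about $d_j$, and dies at age about $T_j$. Summing geometric series in the exponents gives
\begin{equation}\label{par}
\begin{gathered}
\eta_j\le N_j^{-2\delta^3/3},\qquad \Omega_{j+1}d_j=\eta_j\lambda_j^2\ge N_j^{\delta^3},\qquad\kappa_j,\ \Omega_j,\ d_j^{-1}=N_j^{1/2+O(\delta)},\\
T_j=N_j^{-\frac{\alpha}{1+\alpha}+O(\delta)}\le N_j^{-\alpha/3},\qquad T_{j+1}\lesssim N_j^{-50c_0}T_j.
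\end{gathered}
\end{equation}
Since $\alpha<1$, for small $\delta$ we also have
\begin{equation}\label{super}
\sum_{l\ge j}d_l\le N_j^{-\delta}T_j,\qquad\kappa_j^\alpha\le N_j^{-\delta}\Omega_j .
\end{equation}
The ratio $d_j/d_{j-1}=\lambda_j/(\eta_{j-1}\lambda_{j-1}^2)$ is small for odd $j$ and large for even $j$. In both cases
\begin{equation}\label{ratio}
\eta_j\eta_{j-1}\lambda_{j-1}^2\min(1,d_j/d_{j-1})=N_{j+1}^{2\varepsilon}\qquad(j\geq2).
\end{equation}

\subsection{Functions of the phases}

Our phases have the triangular form
\[
\varphi_0=\kappa_1x_2+\varpi_0,\qquad\varphi_j=\xi_j\cdot x+\Phi_j(\varphi_0,\dots,\varphi_{j-1},t)+\varpi_j,
\]
where $\xi_j\in\mathbb Z^2$, the functions $\Phi_j$ are periodic, and the $\varpi_j$ are constants. A periodic function $F$ of finitely many variables $y_0,y_1,\dots$ represents the function $F(\varphi_0,\varphi_1,\dots)$ of $x$. We write $\partial_i=\partial/\partial y_i$. The gradient in $x$ is represented by
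\[
\nabla F=\sum_iV_i\,\partial_iF,\qquad V_0=(0,\kappa_1),\qquad V_j=\xi_j+\sum_{i<j}V_i\,\partial_i\Phi_j .
\]
The operator $|D|^s$ is also represented exactly. To find $(|D|^sF)(y)$, choose $\varpi$ so that $\varphi(0)=y$, and evaluate $|D|^s(F\circ\varphi)$ at $x=0$. This is consistent because a translation in $x$ only changes $\varpi$. All computations will be made in the variables $y$, and $\varpi$ will be chosen at the end.

A function is \emph{of level $j$} if it depends only on $y_0,\dots,y_j$ and, when $j\ge1$, has zero mean in $y_j$. Successive averaging splits any $F$ into components $\cP_jF$ of level $j$. Both $\nabla$ and $|D|^s$ preserve the level, so they commute with $\cP_j$. A product of functions of two different levels has the higher level.

The construction will produce numbers $\tau_j\approx N_j^\varepsilon$. Put $y_i^*=\arcsin(1/\tau_{i+1})$, $G_0=\T$, and
\[
G_j=\big\{|\sin y_{j-1}|\le B_j/\tau_j,\quad|y_i-y_i^*|\le N_{i+1}^{-\varepsilon}(\ell_{j-1}\ell_j)^{-1/2}\ \text{ for }i\le j-2\big\}.
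\]
The set $cG_j$ is obtained by multiplying the right-hand sides by $c$. We write $y^{**}$ for $y^*$ with $y_{j-1}^*$ replaced by $-y_{j-1}^*$. With $\mu_i=N_{i+1}^\varepsilon\ell_j$, define
\[
\norm F_{j,r}=\max_{|l|\le r}\ \mu^{-l}\sup_{G_j}|\partial^lF|,\qquad\norm F_j=\norm F_{j,P}.
\]
Directly from the definitions,
\begin{align}
\norm{F-F(y^*)}_j&\lesssim\gamma_j^2\norm F_{j-1}&&\text{if $F$ depends only on }y_0,\dots,y_{j-2},\label{up}\\
\norm{\cP_jF}_j&\le2\ell_l^P\norm F_l&&\text{if $l>j$ and $F$ is supported in }G_l.\label{down}
\end{align}
Let $\chi_j$ be a cutoff supported in $\frac34G_j$, equal to $1$ on $\frac23G_j$, with $\norm{\chi_j}_{j,r}\lesssim1$, and let $\chi_0=1$. Let $\Pi_j$ be the product over $i\le j$ of smooth Fourier cutoffs in $y_i$ at frequency $\mu_iB_j$. Call $F$ \emph{band-limited} at level $j$ if $|\partial^lF|\lesssim N_j^C(\mu B_j)^l$ for all $l$.

\begin{lemma}\label{interp}
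If $F$ is band-limited, then $\norm F_{j,P+r}\lesssim B_j^r(\norm F_j+N_j^{-M})$ for all $r$ and $M$. The same holds on every box with sides at least $1/(\mu_iB_j)$.
\end{lemma}

\begin{proof}
In the variables $\mu_iB_jy_i$, derivatives of order $P$ are bounded by $B_j^{-P}\norm F_j$, and those of order $P+r'$ are $\lesssim N_j^C$. Interpolate in the at most $r$ variables concerned, with $r'$ arbitrarily large.
\end{proof}

Accordingly, bounds $\norm F_j\lesssim X$ are understood below in the \emph{graded} sense: $\norm F_{j,r}\lesssim B_j^{(r-P)_+}X$ for all $r$. Graded bounds are stable under products. A derivative $\partial_i$ costs at most $\mu_iB_j\le\tau_j^2$.

\begin{lemma}\label{wkb}
Let $\varphi$ be an integer combination of phases, with gradient $W$. Suppose that $|W|\approx K$ within distance $1/(\vartheta K)$ of the support of $F$. Suppose also that there each $\nabla$ falling on $F$ or $W$ costs at most $\vartheta K$, where $\vartheta\le N_j^{-c}$ and $1\le\vartheta K\le K\le N_j^C$. Then
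\[
|D|^s(Fe^{i\varphi})\sim e^{i\varphi}\sum_{q\ge0}\mathcal T_qF,\qquad\mathcal T_0F=|W|^sF .
\]
Here $\mathcal T_q$ is a differential operator, with $q$ derivatives in all falling on $F$ and $W$, and is homogeneous of degree $s-q$ in $W$. Its size is thus $K^s\vartheta^q$. After enough terms, the remainder and any given number of its derivatives are $O(N_j^{-M})$ times the size of $F$.
\end{lemma}

\begin{proof}
Localize $F$ to balls of radius $1/(\vartheta K)$ and rescale. This gives the standard expansion of a pseudodifferential operator on an oscillating function, with large parameter $1/\vartheta$; see \cite[Ch.~VIII]{Tay}. Away from a ball, the contribution of that ball is negligible by non-stationary phase. A derivative in $y$ is a combination of derivatives in $\varpi$. It produces a function of the same type, multiplied by a power of $N_j$, so the remainder may be differentiated.
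\end{proof}

\section{Evolution between births}

Level $j\ge1$ is born during a window $[t_j^-,t_j^+]$ with centre $t_j$ and half-length $\tau_j^{11/10}/\Omega_j$. It \emph{lives} on $[t_j^+,t_j+2T_j]$, and it is \emph{young} while $t-t_j\le N_j^{-10c_0}T_j$. Level $0$ is always young, and we only consider times in the life of level $1$. We shall have $t_{j+1}-t_j\approx d_j$. By \eqref{par} and \eqref{super}, all earlier levels are then young during the whole life of a level.

The unknowns are $\Phi_j$ and a profile $\theta_j$ of level $j$. Put
\[
\psi_j=|D|^{-1}\theta_j,\qquad u_j=\nabla^\bot\psi_j,\qquad K_j(t)=|V_j(y^*,t)|.
\]
Let $\cD_j$ be the material derivative along $u_{<j}$, and let $e_j=\cD_j\varphi_j$. On functions of $y_0,\dots,y_j$,
\[
\cD_j=\partial_t+b^j\cdot\partial+e_j\partial_j,\qquad b^j_i=\cD_j\varphi_i=e_i+\sum_{m=i}^{j-1}\{\psi_m,\varphi_i\}\quad(i<j).
\]
Let $\zeta_j=\zeta((t-t_j)/T_j)$, where $\zeta$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Put $\zeta_0=1$. For the living levels we solve
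\begin{equation}\label{sys}
\partial_t\Phi_j=-\Pi_j\big(b^j\cdot\partial\Phi_j+\xi_j\cdot u_{<j}\big),\qquad
\partial_t\theta_j+K_j^\alpha|\partial_j|^\alpha\theta_j=-\chi_j\Pi_j\cN_j,
\end{equation}
where
\[
\cN_j=b^j\cdot\partial\theta_j+\big(|D|^\alpha-K_j^\alpha|\partial_j|^\alpha\big)\theta_j+\{\psi_j,\theta_{<j}\}+\cP_j\sum_{l\ge j}\zeta_l^2\{\psi_l,\theta_l\}.
\]
Then $e_j=(1-\Pi_j)(b^j\cdot\partial\Phi_j+\xi_j\cdot u_{<j})$. The sum $\sum\zeta_j\theta_j$ solves \eqref{QG} with force $\sum r_j$, where
\[
r_j=(1-\chi_j\Pi_j)\cN_j+e_j\partial_j\theta_j,
\]
up to terms which contain a profile $\theta_j$ with $\zeta_j<1$. We shall see that those terms are negligible.

Write
\[
\theta_j=a_j\big(\mathrm{Re}(A_je^{iy_j})+h_j\big),\qquad V_j=\rho_jV_{j-1}+p_j\frac{V_{j-1}^\bot}{|V_{j-1}|^2},\qquad\Theta_j=\{\varphi_j,\theta_{<j}\}.
\]
Here $A_j$ is independent of $y_j$, the function $h_j$ contains the harmonics $|m|\ge2$ in $y_j$, and $p_j=\{\varphi_{j-1},\varphi_j\}$. The reference values are
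\[
p_j^0=-0.95\,\kappa_j^2,\qquad\rho_j^0(t)=p_j^0a_{j-1}\int_{t_j}^t\frac{\mathrm dt'}{K_{j-1}},
\]
together with a real, time-independent function $A_j^0$ such that $\norm{A_j^0}_j\lesssim1$, $A_j^0(y^*)=1$ and $A_j^0(y^{**})=-1$. We shall propagate the bounds
\begin{equation}\label{H}
\begin{gathered}
\norm{A_j}_j\lesssim1,\qquad\norm{h_j}_j\lesssim N_j^{-c_0},\qquad\norm{A_j-A_j^0}_j\lesssim\tau_j^{-1/3}\ \text{ while $j$ is young},\\
\Big\|\frac{p_j}{p_j^0}-1\Big\|_j+\Big\|\frac{\rho_j}{\rho_j^0\cos y_{j-1}}-1\Big\|_j\lesssim\gamma_j^2,\qquad\norm{\Theta_j}_j\lesssim\tau_j^{-2/3}a_{j-1}\kappa_j^2 .
\end{gathered}
\end{equation}
At level $0$ only the first line applies, with $A_0^0=1$ and $\tau_0=N_0^\varepsilon$.

Two kinds of events interrupt the evolution.

\textit{Recentring.} Let $t_{j+1}^-$ be the first time at which $K_j=\kappa_{j+1}$. At that time we define
\[
\tau_{j+1}^2=\eta_jK_j/K_{j-1}.
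\]
We also cut off $\arg A_j$ to a neighbourhood of $2G_{j+1}$ of size $\approx\mu^{-1}$, on which $A_j^0\geq1/2$, and smooth the result at the frequencies $\mu_iB_{j-1}$. This gives a function $\beta$. We replace $\varphi_j$ by $\varphi_j+\beta$ and rewrite $\theta_j$ accordingly. The function of $x$ that it represents does not change.

\textit{Birth.} At $t_j^+$, level $j$ appears and each lower profile jumps by some $v_i$. The births built in Section 4 have the following properties.
\begin{enumerate}
\item[(B1)] The new level satisfies \eqref{H}. Its profile is $\chi_j\Pi_j$ of a function supported in $\frac14G_j$ with a bounded number of harmonics. The function $\Phi_j$ is in the range of $\Pi_j$, and $|\partial^l\Phi_j|\lesssim N_j^C(\mu B_{j-1})^l$.
\item[(B2)] The jump $v_i$ is in the range of $\chi_i\Pi_i$, and $\norm{v_i}_i\lesssim a_jN_j^{-c_0}$. It is produced by finitely many of the operations occurring in \eqref{sys}, starting from terms supported in $G_j$.
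\end{enumerate}

\begin{proposition}\label{quiet}
After any finite number of such births, \eqref{sys} has a solution during the lives of all the levels, and \eqref{H} holds uniformly in the number of births. Moreover:
\begin{enumerate}
\item[(a)] $\theta_j$ is negligible outside $\frac12G_j$, and it is negligible everywhere when $t\ge t_j+T_j$.
\item[(b)] Its harmonics $|m|\ge\ell_j$ are negligible up to time $t_{j+1}^+$, and at all times where $\sin y_{j-1}\le0$.
\item[(c)] The derivatives of $r_j$ of order at most $P/2$, scaled by $\mu$, are $\lesssim N_j^CB_j^{-P/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Because of $\Pi_j$, the system is an ordinary differential equation with locally Lipschitz right-hand side. We argue by continuity. Assume \eqref{H} with $\lesssim$ replaced by $\le$ and with the right-hand sides multiplied by $\gamma_j^{-1/2}$, where $\gamma_0:=\gamma_1$. We recover \eqref{H} itself, which is stronger when $N_0$ is large. Steps 1 and 2 proceed by induction on $j$. They show in particular that the unknowns are band-limited, so that Lemma \ref{interp} applies.

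\textit{Step 1: Frequencies.}
By \eqref{up}, $V_j$ is constant on each component of $G_j$ up to a relative error $\gamma_j$ in $\norm\cdot_j$. Also $K_j=|\rho_j^0|K_{j-1}(1+O(\gamma_j))$. Since $\sum\gamma_j$ is small, $K_j$ is increasing up to a factor $2$. Hence
\[
c\,\kappa_j\Omega_j(t-t_j)\le K_j\le(C\log N_j)^j\kappa_j\Omega_j(t-t_j).
\]
The lower bound follows from monotonicity. The upper bound follows from the two bounds for $K_{j-1}$ and the inequality $x\log(x/d)\le(x-d)(1+\log(x/d))$. Consequently
\begin{equation}\label{K}
K_j\approx\kappa_j\Omega_j(t-t_j),\qquad|\rho_j^0|\approx\eta_{j-1}\lambda_{j-1}^2\min\Big(1,\frac{t-t_j}{d_{j-1}}\Big),
\end{equation}
the second relation being for $j\ge2$. We always have $|\rho_j^0|\ge\frac12\tau_j^{11/10}$.

It follows that $t_{j+1}-t_j\approx d_j$. By \eqref{ratio}, or directly if $j=1$, we get $\tau_{j+1}\approx N_{j+1}^\varepsilon$. From time $t_{j+1}^-$ on,
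\begin{equation}\label{hier}
a_{j-1}K_{j-1}\lesssim\tau_{j+1}^{-2}a_jK_j,\qquad K_{j-1}\lesssim\eta_jK_j .
\end{equation}

\textit{Step 2: Brackets and drift.}
The decomposition of $V_j$ gives
\[
a_i\norm{\{\varphi_j,\varphi_i\}}_j\lesssim|\rho_j^0|\,a_i\norm{\{\varphi_{j-1},\varphi_i\}}_{j-1}+\kappa_j^2a_iK_i/K_{j-1}.
\]
We iterate this, using \eqref{K}, \eqref{hier} and the growth of $a_{j-1}\kappa_j^2$. For $i<j$ we find
\begin{equation}\label{br}
\norm{\{\varphi_j,\varphi_i\}}_j\lesssim\frac{a_{j-1}}{a_i}\kappa_j^2,\qquad\norm{\{\varphi_i,\theta_{<j}\}}_j\lesssim\tau_j^2a_{j-2}\kappa_{j-1}^2 .
\end{equation}
The second bracket vanishes if $j=1$.

On a function of $y_0,\dots,y_{j-1}$, the operator $\nabla$ costs $B_j^C\tau_jK_{j-1}$. So Lemma \ref{wkb} applies to each harmonic of $\theta_j$. It shows that $|D|^s\theta_j$ is negligible outside $G_j$ and that, for $s\in\{-1,\alpha\}$,
\begin{equation}\label{sym}
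\big\||D|^s\theta_j-|V_j|^s|\partial_j|^s\theta_j\big\|_j\lesssim B_j^C\tau_j|\rho_j^0|^{-1}K_j^s\norm{\theta_j}_j ,
\end{equation}
up to a negligible term. With \eqref{br} and \eqref{K}, this yields
\begin{equation}\label{self}
\norm{\{\psi_j,\varphi_i\}}_j+a_j^{-1}\norm{\{\psi_j,\theta_j\}}_j\lesssim\tau_j^5\frac{a_j\kappa_j^2}{K_j}\lesssim\frac{N_j^{-\delta^3/2}}{t-t_j}\qquad(i\le j).
\end{equation}
We integrate this estimate at a level $1\le m<j$ over the life of level $j$. If $N_m\ge N_j^{\alpha/20}$, the result is $\lesssim N_j^{-2c_0}$. Otherwise it is $\lesssim T_j/d_m\le N_j^{-\alpha/4}$. Level $0$ contributes nothing. Therefore, with the supremum taken over all $y$,
\begin{equation}\label{drift}
\int_{t_j^+}^{t_j+2T_j}\norm{b^j}_j\,\mathrm dt\lesssim N_j^{-2c_0}.
\end{equation}

The coefficients in the equation for $\Phi_j$ belong to lower levels, so their derivatives cost only $\mu B_{j-1}$. By \eqref{drift} and the inequalities of Bernstein and Gronwall, the bound on $\Phi_j$ in (B1) persists. Since $B_j/B_{j-1}$ is a positive power of $N_j$, the error $e_j$ is negligible.

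\textit{Step 3: The functions $p_j$ and $\rho_j$.}
Put $V=V_{j-1}$ and $b=b^j_{j-1}$, and let $\mathsf S$ be the symmetric part of $\nabla u_{<j}$. Differentiating $\cD_j\varphi_{j-1}=b$ and $\cD_j\varphi_j=e_j$ gives, up to negligible terms,
\begin{equation}\label{prho}
\cD_jp_j=\{b,\varphi_j\},\qquad\cD_j\rho_j=-2p_j\frac{V\cdot\mathsf SV^\bot}{|V|^4}+\frac{\nabla b\cdot(V_j-2\rho_jV)}{|V|^2}.
\end{equation}
By \eqref{br} and \eqref{drift}, the terms containing $b$ or $b^j$ cause relative changes $\lesssim N_j^{-c_0}$. By \eqref{hier}, the levels below $j-1$ contribute only a fraction $\tau_j^{-2}$ of $\mathsf S$. Thus \eqref{sym} and \eqref{up} give
\[
-2\frac{V\cdot\mathsf SV^\bot}{|V|^2}=a_{j-1}K_{j-1}\big(\cos y_{j-1}+O(\gamma_j^2)\big).
\]
Integration in time proves the bounds on $p_j$ and $\rho_j$.

\textit{Step 4: The profile.}
The first three terms of $\cN_j$ are linear in $\theta_j$ and preserve its harmonics. We estimate their norms as operators in Duhamel's formula.

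The drift term has norm $\lesssim N_j^{-c_0}$. For the third term, we write
\[
\{\psi_j,\theta_{<j}\}=\Theta_j\partial_j\psi_j+\sum_{i<j}\{\varphi_i,\theta_{<j}\}\partial_i\psi_j .
\]
By \eqref{br}, \eqref{sym} and \eqref{K}, this is $\lesssim B_j^C\tau_j^{-2/3}(t-t_j)^{-1}\norm{\theta_j}_j$. Its operator norm is therefore $\lesssim\tau_j^{-1/2}$.

For the second term, note that $\int K_j^\alpha\,\mathrm dt\lesssim1$ over the whole life, and that this integral is $\lesssim N_j^{-10c_0}$ over the youth. Also, $|\partial_j|^\alpha e^{-r|\partial_j|^\alpha}\Pi_j$ has norm $\lesssim\min(1/r,\tau_j^2)$. By \eqref{sym} and Step 1, the operator norm is $\lesssim\gamma_j$, and it is $\lesssim N_j^{-c_0}$ during youth.

Finally, by \eqref{self}, \eqref{down}, \eqref{ell} and (B2), the last term of $\cN_j$ and the jumps contribute $\lesssim a_jN_j^{-c_0}$ in all. This proves the first line of \eqref{H}.

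\textit{Step 5: Localization and the residual.}
Up to negligible errors, all operators in Step 4 are local in $y_0,\dots,y_{j-1}$. The data and the terms with $l>j$ are concentrated in $\frac14G_j$. Given $R$, choose $\frac13=\mathsf c_1<\dots<\mathsf c_R=\frac12$, and let $X_n$ be the supremum in time of the norm of $\theta_j$ outside $\mathsf c_nG_j$. Step 4 gives
\[
X_{n+1}\le\gamma_j^{1/2}X_n+O(N_j^{-M}).
\]
By (B2), the jumps obey the same local inequality, with summable factors. Since $R$ is arbitrary, the first claim of (a) follows.

The second claim of (a) follows from the same inequality, with $X_n$ the supremum over $t-t_j\ge\frac12T_j(1+n/R)$. Indeed the later levels are dead by then, and $\int K_j^\alpha\,\mathrm dt\ge c_R\log^2N_j$ between two consecutive such times. For (b), let $X_n$ measure the harmonics above $2^nC$ on a decreasing sequence of regions. The linear terms preserve harmonics, and the quadratic term at most doubles them.

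For (c) we need a bound on $\cN_j$ at each time, and the terms with $l\gg j$ require care. We use
\begin{equation}\label{div}
\cP_j\{\psi_l,\theta_l\}=\mathrm{div}\,\cP_j(u_l\theta_l),
\end{equation}
whose norm is $\lesssim N_j^CB_l^C\ell_l^Pa_l^2$. This is summable in $l$, so $\norm{\cN_j}_j\lesssim N_j^C$. Now (c) follows from (a) and the approximation property of $\Pi_j$. Step 4 also gives $\int\norm{r_j}_{j,P+1}\,\mathrm dt\lesssim B_j^Ca_j$.

\textit{Step 6: The bracket $\Theta_j$.}
Adding the equations of the levels $i<j$, we find, up to a negligible term,
\[
\cD_j\Theta_j=\sum_{i<j}\{\varphi_j,E_i\},\qquad E_i=r_i-|D|^\alpha\theta_i-\cP_i\sum_{l\ge j}\zeta_l^2\{\psi_l,\theta_l\}.
\]
By \eqref{br}, it suffices to show that $a_i^{-1}\int\norm{E_i}_{j,P+1}\,\mathrm dt\lesssim\tau_j^{-10}$ over the life of level $j$.

The last term of $E_i$ and the jumps are treated as in Step 4. For the second term, $\int K_i^\alpha\,\mathrm dt\lesssim|\rho_j^0(t_j+2T_j)|^{-\alpha}\lesssim N_j^{-c_0}$. The derivatives of $r_i/a_i$ of order at most $P/2$ are bounded by (c), and are integrated over a time $2T_j$. The higher derivatives gain a factor $\tau_j^{-40}$ when measured at level $j$, by \eqref{ell}. This proves the bound on $\Theta_j$.

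\textit{Step 7: Recentring.}
We have $\norm\beta_j\lesssim\tau_j^{-1/3}$. By (b), multiplying the $m$-th harmonic by $e^{-im\beta}$ preserves the bounds on the profile. By \eqref{br} and \eqref{hier}, the functions $p_j$, $\rho_j$ and $\Theta_j$ change by $\lesssim N_j^{-c_0}$ times $\kappa_j^2$, $|\rho_j^0|$ and $a_{j-1}\kappa_j^2$ respectively. The bound on $\Phi_j$ is preserved by the choice of smoothing. This closes the argument.
\end{proof}

We record two consequences. Just after recentring, the scaled derivatives of $\mathrm{Im}A_j$ of order at most $P/2$ are $\lesssim B_{j-1}^{-P/2}$ on $2G_{j+1}$. Using \eqref{ell} for the other derivatives, we obtain
\begin{equation}\label{real}
\norm{\mathrm{Im}A_j}_{j+1}\lesssim\tau_{j+1}^{-40}.
\end{equation}
Next, let $l$ be the youngest living level. Each rate of change estimated above is $\lesssim\tau_l^{10}/(t-t_l)$, relative to the natural size of the quantity concerned. Differentiating \eqref{sys} and \eqref{prho} repeatedly, we see that
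\begin{equation}\label{slow}
\text{each time derivative of $\theta_i$, $\psi_i$, $V_i$ or $b^i$ costs at most }\tau_l^{10}/(t-t_l).
\end{equation}

\section{Births and the singular solution}

\subsection{The transversal phase}

Let $j\ge2$. We drop the index $j$ from $N,B,\tau,\kappa,\Omega$, and write
\[
y=y_{j-1},\quad z=(y_0,\dots,y_{j-2}),\quad V=V_{j-1},\quad Y=\tau\sin y,\quad L=\tau^{1/10},\quad s=\frac\Omega\tau(t-t_j).
\]
The window is $|s|\le L$. Let $Z$ be the box to which $G_j$ confines $z$. During the window, $\theta_{<j}$ denotes the solution of \eqref{sys} without level $j$.

Call a quantity \emph{tiny} if it is $\lesssim\tau^{-30}$. By Sections 2 and 3, the following are tiny:
\begin{equation}\label{tiny}
\frac{K_{j-2}}\kappa,\quad\frac{\kappa_{j-1}}\kappa,\quad\frac{\kappa^\alpha}\Omega,\quad\frac{\tau^{50}}{\Omega(t-t_{j-1})},\quad\eta_j,\quad h_{j-1},\quad\mathrm{Im}A_{j-1}.
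\end{equation}
By \eqref{slow}, the relative $s$-derivatives of the lower levels are tiny too.

Let $\xi_j$ be a lattice point nearest to $-0.95\,V(y^*,t_j)^\bot$. We introduce a phase $\tilde\varphi=\xi_j\cdot x+\tilde\Phi(z,t)+\varpi_j$, with variable $\tilde y$ and gradient
\[
\tilde V=\tilde\rho V+\tilde pV^\bot/|V|^2.
\]
The angle between the lines spanned by $V$ and $V_{j-2}$ is tiny. Hence at $s=0$ the equation $|\xi_j+\varrho V_{j-2}|=|V|$ has a smooth root $\varrho(z)$ on $2Z$ with $\varrho V_{j-2}\cdot V<0$. We take for $\tilde\Phi$ at $s=0$ a primitive of $\varrho$ in $y_{j-2}$, cut off outside $Z$ and smoothed by $\Pi_j$. For other $s$, we transport $\tilde\varphi$ by $u_{<j-1}$ as in \eqref{sys}, with the cutoff $\Pi_j$. As in Step 2 above, $\cD_{j-1}\tilde\varphi$ is negligible.

At $s=0$, the quantity $|\tilde V|/|V|-1$ is tiny, $\tilde p$ is close to $-0.95\kappa^2$, and $\tilde\rho$ is close to $-0.31$. The analogue of \eqref{prho} shows that the relative variation of $\tilde p$ is tiny. It also shows that $\tau\partial_s\tilde\rho$ is close to $-0.95$ and has tiny $s$-derivatives, because $a_{j-2}K_{j-2}$ is close to $\Omega\tau^{-2}$.

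Let $\mathcal G_m$ be the Fourier multiplier in $y$ with symbol $\mathcal G_m(n)=|V|/|m\tilde V+nV|$. For $m\geq1$ and $(m,n)\neq(1,0)$, we have $1-\mathcal G_m(n)\ge c>0$. The remaining mode crosses the threshold of instability. Put
\[
\omega(z)=-\frac{\tilde p\,\mathrm{Re}A_{j-1}}{\kappa|V|}\Big|_{s=0},
\]
which is close to $0.95$. We cut off and smooth $\omega$ as we did $\tilde\Phi$, with negligible effect on $Z$. Then
\begin{equation}\label{cross}
1-\mathcal G_1(0)=\frac{g(z)s}{\omega\tau}+O\big(\langle s\rangle^2\tau^{-2}\big),\qquad g(z)\ge c>0 .
\end{equation}

\subsection{The linear pulse}

Let $\mathfrak d$ denote an arbitrary product of the operators $\langle s\rangle\partial_s$ and $\tau^{-1}\partial_y$. A function $F(s,y,z)$ has \emph{size $X$ with weight $\mathsf w$} if
\[
|\mathsf w^a\,\mathfrak d\,\partial_z^lF|\lesssim X\mu^lB^{(|l|-P)_+}\qquad\text{for all }a,\ \mathfrak d,\ l.
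\]
The classes $\cA$, $\mathcal S$ and $\mathcal M$ correspond to the weights $\langle s\rangle$, $\langle Y\rangle$ and $1$. Functions in $\mathcal S$ are also required to vanish for $s\le1$. A \emph{wave} of size $X$ is a finite sum
\[
\sum_{m\ne0}\big(F_m+e^{-im\omega sY}H_m\big)e^{im\tilde y},\qquad F_m\in\cA,\quad H_m\in\mathcal S,
\]
with coefficients of size $X$ supported in $z\in\frac14Z$. At a negligible cost, we always cut off the $F_m$ to $|s|\le L/2$. For a given accuracy, only finitely many of these bounds are used.

The product of two waves is a wave plus an element of $\mathcal M$. The product of a wave and an element of $\mathcal M$ is a wave. On a wave, $\partial_s$ costs nothing, while $\partial_y$ and $\partial_z$ cost at most $\tau^3$. The lower levels provide coefficients in $\mathcal M$, by \eqref{slow} and Proposition \ref{quiet}(b). We write $[q]$ for the mean of $q$ in $y$.

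\begin{lemma}\label{calc}
Let $r=F+e^{-im\omega sY}H$ have size $X$.
\begin{enumerate}
\item[(a)] A multiplier in $y$ of order $d\le1$, with coefficients in $\mathcal M$, maps $r$ to a function of the same form and of size $(\tau L)^{d_+}X$. If $d=-1$ and $\langle Y\rangle F$ has size $X$, the image has size $\tau^{-1/2}X$.
\item[(b)] The solution $q=R_mr$ of $\partial_sq+im\omega Yq=r$ that vanishes at $s=-L$ has the same form and size $LX$. Its $\cA$-part has an extra factor $\langle Y\rangle^{-1}$, and $[q]\in\cA$ has size $LX/\tau$.
\item[(c)] If $r\in\cA$, the factor $L$ in (b) is absent. If moreover $r$ is independent of $y$, then $[R_1r]-r/(\omega\tau)$ has size $X/\tau^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $F$, use a dyadic decomposition of the symbol. When $d=-1$, the kernel is in $L^2$, and $\norm{\langle Y\rangle^{-1}}_{L^2_y}\le C\tau^{-1/2}$. For the other term, $H$ is negligible unless $|\cos y|\geq1/2$. In the variable $Y$, the phase is linear with frequency comparable to $s\ge1$. Expand the symbol about this frequency. The terms have the stated form, with a factor $(\tau s)^d$. The remainder decays faster than any power of $s$, because the Fourier coefficients of $e^{-im\omega sY}H$ are $\lesssim X/\tau$ and decay rapidly, at scale $\tau$, away from $\pm m\omega s\tau$.

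(b) The term $H$ is simply integrated in $s$. For $F$, put $H_\infty=\int e^{im\omega Ys'}F\,\mathrm ds'$. For $s\le1$ and $s\ge2$ respectively, write
\[
q=\int_{-\infty}^se^{-im\omega Y(s-s')}F\,\mathrm ds',\qquad q=e^{-im\omega sY}H_\infty-\int_s^\infty e^{-im\omega Y(s-s')}F\,\mathrm ds',
\]
and patch the two formulas. Integration by parts in $s'$ gives the rapid decay of $H_\infty$ in $Y$, and the factor $\langle Y\rangle^{-1}$ in the integrals. The bound on $[q]$ follows, using non-stationary phase in $Y$ for the oscillating part.

(c) The first claim is clear from the formulas above. Let $\chi$ be an even cutoff, equal to $1$ near $0$ and supported in $]-1,1[$. On the support of $1-\chi(\sin y)$ we have $R_1r=r/(i\omega Y)+O(X\tau^{-2})$, and the first term is odd in $y$. With $\chi_*(v)=\chi(v)(1-v^2)^{-1/2}$, the remaining part of the mean is
\[
\frac1\pi\int_0^\infty\widehat{\chi_*}(\omega\tau s')\,r(s-s')\,\mathrm ds'.
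\]
Since $\int_0^\infty\widehat{\chi_*}=\pi$, the claim follows.
\end{proof}

Let $\cL$ be the linearization of the left-hand side of \eqref{QG} at $\theta_{<j}$.

\begin{lemma}\label{solve}
For each wave $r$ of size $X$ there is a wave $w$ of size $LX$ such that $\tau\Omega^{-1}\cL w-r$ has size $\tau^{-2/5}X$, up to a negligible error. There is also a wave $w^0$ of size $1$, with $m=1$ only, such that $\tau\Omega^{-1}\cL w^0$ has size $\tau^{-1/2}$. For $s\ge2$, its $\mathcal S$-part equals
\begin{equation}\label{A0}
A_j^0:=\chi(z)\,Y\exp\Big(\frac{\omega^2(1-Y^2)}{2g}\Big)
\end{equation}
up to size $\tau^{-1/2}$. Here $\chi$ is a cutoff to $\frac14Z$ which equals $1$ on $\frac18Z$.
\end{lemma}

\begin{proof}
We first claim that on the harmonic $m$
\begin{equation}\label{model}
\tau\Omega^{-1}\cL=\partial_s+im\omega Y(1-\mathcal G_m)+O(B^C\tau^{-1}).
\end{equation}
Lemma \ref{wkb}, applied to the phases $m\tilde\varphi+n\varphi_{j-1}$, gives $|D|^{-1}=|V|^{-1}\mathcal G_m$. The further terms are multipliers in $y$ composed with $z$-derivatives, and carry powers of $K_{j-2}/\kappa$. Inserting $\theta_{j-1}\simeq a_{j-1}\mathrm{Re}A_{j-1}\cos y$ into
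\[
\{\psi_{j-1},w\}+\{|D|^{-1}w,\theta_{j-1}\}
\]
then gives the second term of \eqref{model}. The term $\{|D|^{-1}w,\theta_{<j-1}\}$ is an operator of order zero times $\nabla\theta_{<j-1}$. This gradient has size $\Omega\tau^{-2}$, which accounts for the stated error. Every other term has a factor from \eqref{tiny}, with a loss of at most $\tau^{10}$. This covers the drift, the dissipation, and the brackets involving $z$. The claim follows.

By conjugation we may assume $m\geq1$. Let $\mathcal K=\mathcal G_m(1-\mathcal G_m)^{-1}$, with the mode $n=0$ removed if $m=1$. This multiplier has order $-1$. For $m\ge2$, take $q=R_mr$ and $w=q+\mathcal Kq$. The principal part of \eqref{model} maps $w$ to $r+\partial_s\mathcal Kq$, and Lemma \ref{calc} bounds the error by $\tau^{-1/2}LX$.

For $m=1$, let $Q(s,z)$ solve
\begin{equation}\label{herm}
\partial_sQ+gsQ=\omega\tau[R_1r],\qquad Q|_{s=0}=0 .
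\end{equation}
The formula $Q=\omega\tau\int_0^se^{-g(s^2-s'^2)/2}[R_1r]\,\mathrm ds'$ shows that $Q\in\cA$ has size $LX$. This is where the sign of $g$ is used. Put
\[
q=R_1(r-\partial_sQ),\qquad w=Q+q-[q]+\mathcal Kq .
\]
The principal part of \eqref{model} maps $w$ to
\[
r-\partial_s[q]+\partial_s\mathcal Kq+i\omega Y\big((1-\mathcal G_1(0))Q-[q]\big).
\]
By \eqref{cross}, \eqref{herm} and Lemma \ref{calc}(c), the last parenthesis has size $\tau^{-2}LX$. The total error is again $\tau^{-1/2}LX=\tau^{-2/5}X$.

For $w^0$, use the same formulas with $r=0$ and $Q=c(z)\chi(z)e^{-gs^2/2}$. The $\mathcal S$-part of $q$ is then
\[
-\int e^{i\omega Ys}\partial_sQ\,\mathrm ds=ic\chi\,\omega Y\sqrt{2\pi/g}\;e^{-\omega^2Y^2/(2g)},
\]
and we choose $c(z)$ to obtain \eqref{A0}.
\end{proof}

\subsection{The birth}

\begin{proposition}\label{birth}
On the window there is a correction $w+\sum_{i<j}v_i$ of $\theta_{<j}$, of size $a_j$, which vanishes at $t_j^-$ and produces at $t_j^+$ a birth satisfying (B1) and (B2). The additional force is a sum of terms, one for each $i\le j$, which depend on the first $i+1$ phases and obey the bound of Proposition \ref{quiet}(c) at level $i$.
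\end{proposition}

\begin{proof}
We keep the lower phases unchanged, start from $w=a_j\mathrm{Re}\,w^0$ and $v_i=0$, and correct iteratively. Multiplied by $\tau/\Omega$, the current error is a wave plus a function $E\in\mathcal M$. We remove the wave by Lemma \ref{solve}. We add
\[
-\chi_i\Pi_i\int_{-L}^s\cP_iE\,\mathrm ds'
\]
to $v_i$, and we move $(1-\chi_i\Pi_i)\cP_iE$ into the force.

Consider the new linear error $\tau\Omega^{-1}\cL v-\partial_sv$ caused by an increment $v$ of level $i$ and size $X$. By Lemma \ref{wkb}, the velocity of $v$ has size $B^CX$. For $l\neq i$, the bracket of this velocity with $\theta_l$ has level $\max(i,l)$ and contributes $B^C\tau\Omega^{-1}a_lK_lX$. The same holds for $\{\psi_l,v\}$ when $l>i$. By \eqref{hier}, this contribution is at most $B^C\tau^{-1}X$, unless $i<l=j-1$, when it is $B^C\tau X$. The remaining terms are the drift, the dissipation, and the two brackets with $l=i$. They contribute at most $\tau^{-20}X$, as in \eqref{self}.

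We therefore measure the components of level below $j-1$ with the extra weight $\tau^{3/2}$. Allowing for the factor $L$ from the integration, each step reduces the linear errors by $\tau^{-1/3}$. The new quadratic errors are at most $\eta_j\tau^{10}$ times the latest increment. After a bounded number of steps, the error is as small a power of $N$ as we wish, and we move it into the force too.

The $v_i$ and the harmonics $|m|\ge2$ originate from quadratic terms, so they have size $a_j\eta_j\tau^{20}$. With \eqref{ell}, this gives (B2). The first harmonic is corrected by size $a_j\tau^{-2/5}$.

The terms moved into the force are estimated as in Step 5 of Proposition \ref{quiet}. Indeed $\norm{\Omega\tau^{-1}\cP_iE}_i\lesssim N_i^C$, by \eqref{div} for the terms with factors of higher level. Moreover $\cP_iE$ is negligible outside $\frac35G_i$, by locality.

Finally we cut off the coefficients $H_m$ to $|Y|\le B/4$ and apply $\chi_j\Pi_j$ to them. This changes the force by $N^CB^{-P/2}$. At $s=L$ the $\cA$-parts vanish, and we set
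\[
\varphi_j=\tilde\varphi-L\omega Y,\qquad\theta_j=\sum_mH_m|_{s=L}\,e^{imy_j}.
\]
Up to errors $\lesssim\tau^{-20}$ relative to the main terms,
\[
p_j=\tilde p,\qquad\rho_j=\tilde\rho-L\omega\tau\cos y .
\]
Together with \eqref{up}, this gives the bounds on $p_j$ and $\rho_j$ in \eqref{H}. By \eqref{br}, \eqref{hier} and \eqref{real},
\[
\Theta_j=a_{j-1}\tilde p\,\mathrm{Re}A_{j-1}\sin y+O(a_{j-1}\kappa^2\tau^{-2}).
\]
Since $|\sin y|\le B/\tau$ on $G_j$, the bound on $\Theta_j$ holds as well. This proves (B1).
\end{proof}

\subsection{The singular solution}

From now on $\sigma=t-T_*$, an unlabelled norm is the $L^2(\T^2)$ norm, and
\[
\cB_bw=\{|D|^{-1}b,w\}+\{|D|^{-1}w,b\},\qquad\cL=\partial_t+\cB_{\bar\theta}+|D|^\alpha .
\]

\begin{proposition}\label{back}
There is a continuous solution $\bar\theta$ of \eqref{QG} on $[0,T_*+\sigma_0]$, for some $T_*,\sigma_0>0$, with $\bar\theta(0)=0$ and force $\bar f\in L^\infty_tC^k$. It is smooth in $x$, locally uniformly for $t\ne T_*$. For $\sigma>0$ and all $m$,
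\begin{equation}\label{poly}
\norm{\bar\theta(t)}_{C^m}\le C_m\sigma^{-C(m+1)} .
\end{equation}
Given $M$, every time $T_*+\sigma$ with $\sigma>0$ small enough is the left endpoint of an interval $I$, with $\sigma^C\le|I|\le\sigma/10$, which carries mean-zero functions $w^1,w^2$ such that
\[
\norm{\cL w^i}\le\sigma^M,\qquad\sigma^C\le\norm{w^1}\le\sigma^{-C}\qquad\text{on }I.
\]
Moreover $w^2=0$ on the first half of $I$, and $\norm{w^2}\ge\sigma^C$ at the right endpoint. The constant $C$ does not depend on $m$ or $M$.
\end{proposition}

\begin{proof}
\textit{Step 1: Construction.}
Put $\tau_1=N_1^\varepsilon$, $t_1^+=1$ and $Y=\tau_1\sin y_0$. Let $\xi_1$ be a lattice point nearest to $-0.95V_0^\bot$. At time $1$ we take
\[
\theta_0=\cos y_0,\qquad\Phi_1=-0.95\,\tau_1^{1/10}Y,\qquad A_1^0=Ye^{(1-Y^2)/2},
\]
and we let $\theta_1$ be $a_1A_1^0\cos y_1$, cut off and smoothed as above. Then (B1) holds. A smooth force reaches this state from zero. We now alternate Propositions \ref{quiet} and \ref{birth}. The times $t_j$ converge to some $T_*$, at which every level is young, by \eqref{super}.

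To continue past $T_*$, stop the births after level $n$ and let $n\to\infty$. For fixed $j$, the unknowns are bounded in every spatial norm. They are uniformly Lipschitz in time, apart from summable jumps before $T_*$, and the series in $\cN_j$ converges uniformly by \eqref{div}. A diagonal subsequence therefore converges to a solution of \eqref{sys} after $T_*$, which joins the earlier one continuously.

Choose $\varpi$ so that $\varphi_j(0,T_*)=y_j^*$ for all $j$. Let $\bar\theta$ be the function represented by $\sum\zeta_j\theta_j$, with the corrections added during the windows. It is continuous, since the terms are $\lesssim a_j$.

A derivative in $x$ of a function of the first $j+1$ phases costs at most $N_j^C$. Hence the force at level $j$ has $C^k$ norm $\lesssim N_j^{C(k+1)}B_j^{-P/2}$. For large $P$, this is summable uniformly in time. At any time other than $T_*$ only finitely many levels are present. After $T_*$ they satisfy $N_j\le\sigma^{-C}$, which gives \eqref{poly}.

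\textit{Step 2: Test pulses.}
Let $j$ be the largest even index with $\sigma\le N_j^{-20c_0}T_j$. Then level $j$ is young, $\sigma=N_j^{-\alpha/(1+\alpha)+O(\delta)}$, and every living level has $N_l\le N_j^2$.

We repeat Sections 4.1 and 4.2 with level $j$ as the parent. We centre the box $Z$ at $y^{**}$, and take $\kappa=K_j(t)$, $\Omega=a_j\kappa$ and $\tau^2=\eta_jK_j/K_{j-1}$. Since $j$ is even, \eqref{K} and \eqref{ratio} give $\tau\approx N_{j+1}^\varepsilon$. Since $\alpha<1$, we have $\Omega\sigma\ge N_j^\delta$. For this computation only, we recentre $\varphi_j$ so as to make $A_j$ positive on $Z$. Then \eqref{tiny} holds, the lower levels are slow by \eqref{slow}, and Proposition \ref{quiet}(b) applies on $Z$.

The levels $l>j$ are supported away from $Z$. By Lemma \ref{wkb}, their interaction with a wave supported in $Z$ is negligible. Iterating Lemma \ref{solve} from $\mathrm{Re}\,w^0$, we thus obtain a pulse with $\cL w=O(\sigma^M)$.

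Let $I$ have length $L\tau/\Omega$. Let $w^1$ and $w^2$ be the pulses centred at its left and right endpoints, with their means removed. As the pulses have small support, removing the means changes their norms by at most a factor $2$.

It remains to prove the lower bounds. For each $s\ge0$ we have $\sup_y|w^0|\ge c$ at the centre of $Z$. Indeed, $w^0$ is close to $Q$ where $|Y|$ is large, which settles bounded $s$. For large $s$, $|w^0|$ is close to $1$ at $Y=1$.

These values are attained in physical space. By \eqref{drift}, along the trajectory of $u_{<j}$ through $(0,T_*)$, the phases $\varphi_0,\dots,\varphi_{j-1}$ stay within a tiny distance of $y^*$. A displacement of length $O(1/(\tau_jK_{j-1}))$ parallel to $V_{j-1}$ brings them within a tiny distance of $y^{**}$. On a surrounding ball of radius $C/\kappa$ they barely change, while $(\varphi_j,\tilde\varphi)$ takes all values. Since the gradient of the pulse is at most $\sigma^{-C}$, the $L^2$ lower bounds follow.
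\end{proof}

\section{Non-uniqueness}

In this section $C$ may depend on $\alpha$ and $k$. Let $U_b(t,t')$ be the propagator of $\cL+\cB_b$ on mean-zero functions, and let $U=U_0$.

By \eqref{poly}, there is $h=\sigma^{C}$ such that $\norm{U_b}\le2$ on intervals of length $3h$, whenever $\norm b_{C^1}\le1$. We may assume $3h\le|I|/2$. For $\cL w=0$ and $m\ge1$, the energy estimate reads
\[
\frac{\mathrm d}{\mathrm dt}\norm w_{H^m}^2+c\norm w_{H^{m+\alpha/2}}^2\le C_m\sum_{l\le m}\sigma^{-C(m-l+1)}\norm w_{H^l}\norm w_{H^m}.
\]
Put $X=\norm w_{H^m}/\sup_{[t-h,t]}\norm w$. By interpolation, $X'\le-cX^{1+\alpha/m}$ as long as $X\ge C_m\sigma^{-Cm}$. Hence
\begin{equation}\label{smooth}
\norm{w(t)}_{H^m}\le C_m\sigma^{-Cm}\sup_{[t-h,t]}\norm w .
\end{equation}
The same estimate holds backward in time for the adjoint equation.

Call a nonzero mean-zero function $v$ \emph{regular} if $\norm v_{H^{20}}\le\sigma^{-C_1}\norm v$. We interpolate in \eqref{smooth} with $m$ large, and obtain a constant $C_1$ with the following property:
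\begin{equation}\label{reg}
\text{for every $M$ and all small $\sigma$, $w(t)$ is regular if }\ \norm{w(t)}\ge\sigma^M\sup_{[t-h,t]}\norm w>0 .
\end{equation}
It is essential that $C_1$ does not depend on $M$.

The next lemma, proved in the appendix, couples any two regular functions at a polynomial cost.

\begin{lemma}\label{couple}
Given $m_1$ and $C_2$, there are $C$ and $\Delta=\sigma^{C'}\le h$ such that the following holds for small $\sigma$. For any regular $v$ and $v'$ there is a smooth $b$, supported in $]t,t+\Delta[$, such that
\[
\norm b_{C^1_tC^{m_1}_x}\le\sigma^{C_2},\qquad|\langle U_b(t+\Delta,t)v,v'\rangle|\ge\sigma^C\norm v\norm{v'} .
\]
Each derivative of $b$ is bounded by a power of $1/\sigma$.
\end{lemma}

We take $m_1=k+30$, and we take $C_2$ so large that $\cL b$ is bounded in $C^k$. This is possible by \eqref{poly}.

\begin{proposition}\label{stage}
There is $M_0$ with the following property. Let $w(t_0)$ be regular, with $\sigma=t_0-T_*$ small. Then there exist $t_1\in[t_0+h,t_0+\sigma/10]$ and a sum $b$ of two perturbations from Lemma \ref{couple}, supported in $]t_0,t_1[$, such that $w(t)=U_b(t,t_0)w(t_0)$ is regular at $t_1$ and
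\[
\norm{w(t_1)}\ge\sigma^{-1}\norm{w(t_0)},\qquad\sup_{[t_0,t_1]}\norm w\le16\,\sigma^{-2M_0}\norm{w(t_0)} .
\]
\end{proposition}

\begin{proof}
Put $\Gamma=\sigma^{-M_0}$, and use Proposition \ref{back} with $M\gg M_0$. The constants $C$ below do not depend on $M_0$.

Suppose that $\norm{U(t,t')}<\Gamma$ whenever $t_0+2h\le t'\le t$ in $I$. Duhamel's formula would then give $\norm{w^2}\le\Gamma\sigma^M$, a contradiction. So there is a first $t_1\in I$ such that $\norm{U(t_1,t')}=\Gamma$ for some $t'\ge t_0+2h$. Then $t_1-t'>3h$, and $U$ has norm at most $2\Gamma$ on every subinterval of $[t_0,t_1]$. Duhamel's formula for $w^1$ now gives the first of the bounds
\[
\norm{U(t',t_0+\Delta)}\ge\sigma^C,\qquad\norm{U(t_1,t'+\Delta)}\ge\Gamma/2 ,
\]
and the second follows from $\Delta\le h$.

By the first bound, some adjoint solution has norm $1$ at $t'$ and norm at least $\sigma^C$ at $t_0+\Delta$. It is regular at the latter time, by \eqref{reg}. We couple $w(t_0)$ to it by Lemma \ref{couple}, and obtain $\norm{w(t')}\ge\sigma^C\norm{w(t_0)}$.

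By \eqref{reg} again, $w(t')$ is regular. We couple it to an adjoint solution provided by the second bound. This gives
\[
\norm{w(t_1)}\ge\sigma^C\Gamma\norm{w(t_0)} .
\]
Choose $M_0=C+1$. The upper bound follows from the bounds on the propagators, and $w(t_1)$ is regular by \eqref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Decrease $\sigma_0$ so that Proposition \ref{stage} applies for $\sigma\le\sigma_0$. Start from $\cos x_1$ at time $T_*+1/n$, and apply the proposition repeatedly until a stage ends after $T_*+\sigma_0/2$. This takes finitely many stages. We obtain a perturbation $b_n$ and a solution $w_n$ of $(\cL+\cB_{b_n})w_n=0$, which we normalize to have norm $1$ at the end of the last stage.

For small $\sigma$, at least $c\log(1/\sigma)$ stages start between $T_*+\sigma$ and $T_*+\sqrt\sigma$. Each of them multiplies the norm by at least $\sigma^{-1/2}$. Hence, uniformly in $n>1/\sigma$,
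\[
\norm{w_n(T_*+\sigma)}\le C\sigma^{c\log(1/\sigma)-2M_0}.
\]
The estimate \eqref{smooth} remains valid for $m=k+3$ in the presence of $b_n$. So for $n\geq2/\sigma$, the $H^{k+3}$ norm is also smaller than any power of $\sigma$.

On compact subsets of $]T_*,T_*+\sigma_0]$, the functions $b_n$ and $w_n$, and their time derivatives, are bounded in every spatial norm. A subsequence converges to a pair $(b,w)$ such that
\[
(\cL+\cB_b)w=0,\qquad\norm{w(T_*+\sigma)}_{C^{k+1}}=O(\sigma^M)\quad\text{for all }M,
\]
and $\norm w=1$ at some time not earlier than $T_*+\sigma_0/2$. By forward uniqueness for the linear equation, $w(t)\ne0$ for $T_*<t\le T_*+\sigma_0/2$.

Extend $b$ and $w$ by zero to $t\le T_*$. Cut off $\bar\theta$ smoothly in time near $T_*+\sigma_0$, and continue $w$ as a solution of the linear equation. Define
\[
\theta^\pm=\bar\theta+b\pm w,\qquad f=\bar f+\cL b+\{|D|^{-1}b,b\}+\{|D|^{-1}w,w\}.
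\]
The terms linear in $w$ cancel, so both functions solve \eqref{QG} with the same force $f\in L^\infty_tC^k$. They are strong solutions on either side of $T_*$, and they are continuous across it. Hence the weak formulation and the energy equality hold on $[0,\infty[$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{couple}]
Normalize $\norm v=\norm{v'}=1$.

\textit{Step 1: Two oscillations.}
Let $\chi$ be smooth and let $n$ be a large integer. Then
\[
\cB_{\chi e^{inx_1}}v=e^{inx_1}\big(-in\chi\,\partial_{x_2}|D|^{-1}v+O(1)\big),\qquad\cB_{e^{-inx_1}}F=\{e^{-inx_1},(n^{-1}-|D|^{-1})F\}.
\]
On the mode $(n,0)+l$, the symbol of $n^{-1}-|D|^{-1}$ is $l_1n^{-2}+O(|l|^3n^{-3})$. We combine these facts, and argue in the same way for any direction $\xi\in\mathbb Z^2\setminus\{0\}$. This gives
\[
\cB_{e^{-in\xi\cdot x}}\cB_{\chi e^{in\xi\cdot x}}v=c_\xi\mathcal E_{\chi,\xi}v+O(1/n),\qquad\mathcal E_{\chi,\xi}v=\partial_\xi\partial_{\xi^\bot}\big(\chi\,\partial_{\xi^\bot}|D|^{-1}v\big),
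\]
with $c_\xi\ne0$. The error is measured in Sobolev norms, with a loss of at most six derivatives on $v$ and a fixed number on $\chi$.

\textit{Step 2: Four oscillations.}
Choose $\xi\in\{(1,0),(0,1)\}$ and $\xi'\in\{(1,0),(1,1)\}$ so that
\[
F=\partial_{\xi^\bot}|D|^{-1}v,\qquad F'=\partial_{\xi'}\partial_{\xi'^\bot}v'
\]
have norms at least $1/2$. By regularity, each of them has constant sign and modulus at least $c$ on some ball of radius $\sigma^C$. Let $\mathsf G$ be the kernel of $|D|^{-1}$, and put $E=\partial_{\xi'^\bot}\partial_\xi\partial_{\xi^\bot}\mathsf G$. For cutoffs with disjoint supports,
\[
\langle\mathcal E_{\chi',\xi'}\mathcal E_{\chi,\xi}v,v'\rangle=\iint(\chi'F')(x')\,E(x'-x)\,(\chi F)(x)\,\mathrm dx\,\mathrm dx'.
\]
The kernel $\mathsf G$ is real analytic away from $0$, and $\mathsf G-c/|x|$ is analytic near $0$. Thus $E$ is analytic and not identically zero, and $|x|^4E$ is analytic in polar coordinates up to $|x|=0$. By compactness, these functions vanish to bounded order.

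Consequently every ball of radius $\sigma^C$ contains a ball, whose radius is a higher power of $\sigma$, on which $E$ has constant sign and $|E|$ is at least a power of $\sigma$. We choose nonnegative cutoffs $\chi,\chi'$ accordingly, so that the integral has modulus at least $\sigma^C$. Now take $n$ comparable to a large power of $1/\sigma$, and pass to real or imaginary parts. We obtain real functions $b_1,\dots,b_4$, each of whose derivatives is bounded by a power of $1/\sigma$, such that
\[
|\langle\cB_{b_4}\cB_{b_3}\cB_{b_2}\cB_{b_1}v,v'\rangle|\ge\sigma^C .
\]

\textit{Step 3: Realization in time.}
Let $\phi_i\geq0$ be a bump of integral $\Delta/8$, supported in the $i$-th quarter of $]t,t+\Delta[$. For $z\in[-z_0,z_0]^4$ put
\[
b=\sum_{i=1}^4z_i\phi_ib_i,\qquad J(z)=\langle U_b(t+\Delta,t)v,v'\rangle .
\]
On subintervals, $U_b$ differs from the identity by $O(\Delta\sigma^{-C})$, with a loss of one derivative. Duhamel's formula therefore gives
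\[
\partial_{z_1}\partial_{z_2}\partial_{z_3}\partial_{z_4}J=(\Delta/8)^4\big(\langle\cB_{b_4}\cB_{b_3}\cB_{b_2}\cB_{b_1}v,v'\rangle+O(\Delta\sigma^{-C})\big).
\]
Choose $\Delta$ to be a power of $\sigma$ so small that the main term dominates. Then choose $z_0$ to be a power of $\sigma$ so small that $b$ obeys the required bound. Integrating over the cube, we find that $|J|\ge\sigma^C$ at one of its vertices.
\end{proof}

\end{document}
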